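\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\title{Homeomorphisms of Aspherical Manifolds \\ and the Entropy Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\sub}{\subset}
\newcommand{\pa}{\partial}
\newcommand{\bb}{\mathbb}
\newcommand{\spr}{\operatorname{sp}}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{conclusion*}{Conclusion}
\newtheorem*{proposition*}{Proposition}
\newtheorem*{definition*}{Definition}
\newtheorem*{lemma*}{Lemma}

\begin{document}
\maketitle

\begin{abstract}
In every dimension $\ge 39$, we construct homeomorphisms of closed manifolds covered by Euclidean space whose topological entropy is an arbitrarily small fraction of the logarithm of their spectral radius on homology. Thus Katok's entropy conjecture for aspherical manifolds fails even for homeomorphisms.
\end{abstract}

\section{Introduction}

A self map $f$ of a closed manifold has two basic growth rates. The topological entropy $h(f)$ counts orbits, and the spectral radius $\spr(f)$ of the action on real homology measures the growth of cycles. Shub's entropy conjecture \cite{shub} compares the two by the inequality
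\[
h(f)\ge \log\spr(f).
\]
Yomdin \cite{yomdin} proved it for $C^\infty$ maps. Some hypothesis is necessary: Pugh \cite{pugh} found a homeomorphism that violates the inequality, and a noninvertible $C^1$ counterexample was recently announced in \cite{openai}.

There is a long-standing expectation that asphericity can take the place of smoothness. Manning \cite{manning} showed that the eigenvalues on the first homology obey the inequality for every continuous map, and the homology of an aspherical manifold is determined by its fundamental group. Misiurewicz and Przytycki \cite{misp} proved the full inequality for continuous maps of tori. In 1977, Katok \cite{katok} conjectured that it holds for all continuous maps of a closed manifold whose universal cover is homeomorphic to Euclidean space. Marzantowicz and Przytycki confirmed this for nilmanifolds \cite{mp1}, and then for aspherical manifolds with virtually nilpotent fundamental group \cite{mp2}. See \cite{fl} for related results on infra-solvmanifolds.

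Our concern is the invertible case of the conjecture. For arbitrary maps, the manifold hypothesis has little force, because the reflection construction \cite{davis1} makes any finite aspherical complex a retract of a closed aspherical manifold. The self maps obtained from such retractions have degree zero. A homeomorphism, on the other hand, comes from an automorphism of a Poincar\'e duality group, and such automorphisms are much harder to produce.

We will find the automorphisms as monodromies of an aspherical manifold that fibers over the circle in many ways. The manifold is glued from products of aspherical pieces by Dehn twists, in a variant of the polyhedral products of \cite{davis2}. The other ingredients are the Morse theory of Bestvina and Brady \cite{bb} in the form used by Jankiewicz, Norin and Wise \cite{jnw}, the fibering theorem of Stallings \cite{st1}, the idea from \cite{shub,pugh} that a cone point can carry homological growth without carrying entropy, and the inverse limit technique of Brown \cite{brown} and Barge and Martin \cite{bm}.

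\begin{theorem*}
For every $d\ge 39$ and every $\epsilon>0$, there are a closed smooth $d$-manifold with universal cover homeomorphic to ${\bb R}^d$, and a homeomorphism $F$ of this manifold, such that
\[
\spr(F)>1,\qquad h(F)<\epsilon\log\spr(F).
\]
\end{theorem*}

The bound on the dimension comes from an embedding argument, and we have not tried to optimize it. We do not know whether the entropy can be made zero.

The manifolds in the theorem are products $P\times T^{d-8}$, where $P$ is the fiber of a closed aspherical $9$-manifold $M$. There is a sequence of fibrations of $M$ whose monodromy flows become slower and slower, except in a fixed compact region. This region contains a fibered $3$-manifold $N$, which contributes the eigenvalue $-(3+\sqrt5)/2$ to every monodromy. However, the fundamental group of $N$ has abelian image in that of $M$. Consequently, in the universal cover, the iterates of a cell spread over rather few cells, and the homological growth is due to the large multiplicities with which these cells are covered. A homeomorphism does not have to pay for the multiplicities with entropy.

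\section{Construction}

The proof has seven steps. The first five construct and analyze the monodromies, and the last two lower the entropy. We often use the variational principle \cite{walters}: the entropy of a continuous self map of a compact metric space is the supremum of the entropies of its ergodic invariant probability measures.

\bigskip

\noindent{\bf Step 1}. A twisted reflection construction.

\bigskip

Let $K$ be the barycentric subdivision of the boundary of a tetrahedron. It is a flag complex, and its vertices have three colors. Color $1$ consists of the original vertices $a_1,\dots,a_4$. Color $2$ consists of the centers $b_i$ of the faces opposite to $a_i$. Color $3$ consists of the midpoints $c_{ij}$ of the edges $a_ia_j$. Thus $a_i$ is adjacent to $b_j$ exactly when $i\ne j$, and the neighbors of $c_{ij}$ are $a_i,a_j,b_k,b_l$, where $\{i,j,k,l\}=\{1,2,3,4\}$. We give the vertices the weights
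\[
\delta(a_1,\dots,a_4)=(3,2,1,0),\quad
\delta(b_1,\dots,b_4)=(3,1,2,0),\quad
\delta(c_{ij})=0.
\]
Let $Y$ be the simple $3$-dimensional polytope dual to $K$. It has a face $Y_\sigma$ for each simplex $\sigma$ of $K$, including $Y_\emptyset=Y$.

Let $Z$ be a compact smooth manifold with boundary $S$, and let $\tau$ be a diffeomorphism of $S$. For each $\sigma$, we take the piece
\[
Y_\sigma\times Z_1^\sigma\times Z_2^\sigma\times Z_3^\sigma,
\]
where $Z_i^\sigma=Z$ if $\sigma$ has a vertex of color $i$, and $Z_i^\sigma=S$ otherwise. Suppose $v\in\sigma$ has color $i$. Then we identify a point $(y,z_1,z_2,z_3)$ of the piece for $\sigma-v$, in case $y\in Y_\sigma$, with the point of the piece for $\sigma$ obtained by changing $z_i$ to $\tau^{\delta(v)}(z_i)$. Call the result $M(Z,\tau)$.

Fix a collar of $S$ in $Z$ and compatible collars of the facets of $Y$. Along each gluing, the collar coordinates of $Y_v$ and of $S$ combine into one real coordinate. This makes $M(Z,\tau)$ a closed smooth manifold of dimension $3+3\dim S$. Smooth functions on the pieces give a smooth function on $M(Z,\tau)$ if they match and are independent of these collar coordinates near the gluings.

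We also need a simpler model of the homotopy type. Let $B_i$ be obtained from $S$ by attaching one copy $Z_v$ of $Z$ for each vertex $v$ of color $i$, using $\tau^{\delta(v)}$. For $z\in B_1\times B_2\times B_3$, let $\sigma(z)$ be the set of $v$ such that a coordinate of $z$ lies in $Z_v-S$. For a subcomplex $L\sub K$, put
\[
B_L=\{z\in B_1\times B_2\times B_3\colon \sigma(z)\in L\}.
\]
Forgetting $y$ gives a map $M(Z,\tau)\to B_K$, and the preimage of $z$ is the cell $Y_{\sigma(z)}$. A cell-like map between compact ANRs is a homotopy equivalence \cite{lacher}. This applies to our map, and also to its restrictions over the subpolyhedra used below.

\begin{lemma*}
Suppose $Z$ and $S$ are connected. If $Z$ is orientable, then so is $M(Z,\tau)$. If $Z$ and $S$ are aspherical and $\pi_1S\to\pi_1Z$ is injective, then $M(Z,\tau)$ is aspherical.
\end{lemma*}

\begin{proof}
By van Kampen's theorem for $B_K$, the fundamental group is generated by the fundamental groups of the pieces. This gives the first statement.

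For the second, we show that if $L$ is a full subcomplex and $v$ is a vertex of $L$, then $B_L$ is aspherical and $B_{L-v}\to B_L$ is $\pi_1$-injective. We induct on the number of vertices, starting from $B_\emptyset=S\times S\times S$. Since $K$ is flag, the link $L'$ of $v$ in $L$ is a full subcomplex of $L-v$. By induction, $B_{L'}\to B_{L-v}$ is a $\pi_1$-injective map of aspherical spaces. As $L'$ has no vertex with the color of $v$, we may write $B_{L'}=S\times B'$, with $B'$ aspherical. Then
\[
B_L=B_{L-v}\cup_{S\times B'}(Z_v\times B')
\]
is a union of aspherical complexes along a $\pi_1$-injective aspherical subcomplex. By Whitehead's theorem, such a union is aspherical, and both parts are $\pi_1$-injective.
\end{proof}

\bigskip

\noindent{\bf Step 2}. A fibered $3$-manifold.

\bigskip

Let $N=M([-1,1],id)$. This is the $3$-dimensional Tomei manifold \cite{tomei}. Here $B_i$ is a graph with two vertices $\pm1$ and one edge for each $v$ of color $i$, and $B_K$ is a cube complex with eight vertices, each having link $K$. By Gromov's link condition (see \cite{davis1}), $N$ is aspherical.

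Orient each edge from $-1$ to $1$. Assigning $\delta(v)$ to all edges of $B_K$ labeled $v$ gives a cocycle, and hence a primitive class $\omega\in H^1(N;{\bb Z})$. For $t\in{\bb C}^*$, let ${\bb C}_t$ be the local system with holonomy $t^\omega$.

\begin{proposition*}
The class $\omega$ is represented by a smooth fibration $N\to{\bb R}/{\bb Z}$. If $t^2+3t+1=0$, then $H^1(N;{\bb C}_t)\ne0$.
\end{proposition*}

\begin{proof}
The cocycle $\delta-\frac32$ represents $\omega$ over ${\bb R}$ and is nonzero on every edge. It therefore defines a Morse function, in the sense of \cite{bb}, on the universal cover of $B_K$. Each ascending or descending link is the full subcomplex of $K$ spanned by
\[
\{a_1,a_2\}\text{ or }\{a_3,a_4\},\qquad
\{b_1,b_3\}\text{ or }\{b_2,b_4\},
\]
together with all or none of the $c_{ij}$. The two chosen pairs have exactly one index in common, so these four vertices span a path. (This is the legal system on the cube graph in \cite[Section 5.1]{jnw}.) If $c_{ij}$ is adjacent to neither of the chosen $a$'s, then it is adjacent to the chosen $b$ with the common index. So all the links are nonempty and connected, and $\ker\omega$ is finitely generated by \cite[Theorem 4.1]{bb}. The aspherical $3$-manifold $N$ is irreducible by the Poincar\'e conjecture, and the theorem of Stallings \cite{st1} gives the fibration.

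For the second statement, we encode a $0$-cochain $(x_-,x_+)$ on $B_i$ by the affine function $x_+\zeta_i-x_-$ of a variable $\zeta_i$. Its twisted coboundary on the edge $v$ is its value at $t^{\delta(v)}$. Taking tensor products, we see that a twisted $1$-cochain on $B_K$ is a family of polynomials $s_v$, where $s_v$ is affine in each of the two variables whose colors differ from that of $v$. Regard $s_v$ as a function on the plane $\zeta_i=t^{\delta(v)}$ in ${\bb C}^3$, where $i$ is the color of $v$. The family is a cocycle if $s_v$ and $s_w$ agree on their common line whenever $v$ and $w$ are adjacent. If it is a coboundary, then all $s_v$ are restrictions of one function on ${\bb C}^3$.

Put $p_i=t^{\delta(a_i)}$ and $q_i=t^{\delta(b_i)}$. The $p_i$ are distinct, and so are the $q_i$. The vector $e=(2,-1-t^3,-1-t^3,2t^3)$ satisfies
\[
\sum e_i=\sum e_ip_iq_i=0,\qquad
\sum e_ip_i=\sum e_iq_i=-t(t-1)^2(t^2+3t+1)=0.
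\]
Let $V_p\sub{\bb C}^4$ be the plane of vectors $(x(p_i))_i$ with $x$ affine, and define $V_q$ similarly. By Lagrange interpolation, the annihilator $V_p^\perp$ consists of the vectors with entries $x(p_i)/\prod_{j\ne i}(p_i-p_j)$. Hence the diagonal matrix $D$ with
\[
D_{ii}=e_i\prod_{j\ne i}(p_i-p_j)(q_i-q_j)
\]
is annihilated by $V_p^\perp\otimes V_q^\perp$, and so lies in ${\bb C}^4\otimes V_q+V_p\otimes{\bb C}^4$. In other words, there are affine functions $s_{a_i}(\zeta_2)$ and $s_{b_j}(\zeta_1)$ such that
\[
s_{a_i}(q_j)-s_{b_j}(p_i)=D_{ij}.
\]
For $i\ne j$, this is the cocycle condition for the edge $a_ib_j$. Define $s_{c_{ij}}(\zeta_1,\zeta_2)$ by interpolating the resulting values on the grid $\{p_i,p_j\}\times\{q_k,q_l\}$. Then the remaining cocycle conditions hold. Since $D_{11}\ne0$, the cocycle is not a coboundary.
\end{proof}

The two roots of $t^2+3t+1$ are inverse to each other, so conventions about the direction of holonomy will not matter.

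\bigskip

\noindent{\bf Step 3}. The aspherical $9$-manifold and its fibrations.

\bigskip

Let $W$ be the torus ${\bb R}^2/{\bb Z}^2$, with coordinates $(x_1,x_2)$, minus small open disks around $(0,0)$ and $(0,\frac12)$. Give a thin collar of each boundary circle coordinates $(\theta,r)\in{\bb R}/{\bb Z}\times[0,4]$, with $r=0$ on the boundary, and put $r=4$ outside the collars. We let $\theta$ follow the boundary orientation on one circle and the opposite orientation on the other. Then there is a smooth map
\[
\beta\colon W\to{\bb R}/{\bb Z}
\]
that equals $\theta$ on both collars. We also choose a smooth map
\[
\alpha\colon W\to{\bb R}/{\bb Z}
\]
that is locally constant on $\{r\le2\}$, is a submersion on $\{r>2\}$, and equals $x_1$ outside the collars. For example, compose $x_1$ with a map that collapses each component of $\{r\le2\}$ to a point.

Let $Z_0$ be the handlebody $W\times[-1,1]$, and let $S=\pa Z_0$. We regard $\alpha,\beta,r$ as functions on $Z_0$. Rotation in $\theta$ is a circle action on $\{r<4\}$. We round the corners equivariantly inside $\{r<\frac12\}$, and use an equivariant collar of $S$ that preserves $\theta$ and is vertical over $\{r\ge\frac12\}$.

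Write $W'=\{r\ge1\}\sub W$. Choose a smooth rotation invariant function $\chi\colon S\to[0,1]$ that is $0$ near $W'\times\{-1\}$ and $1$ near $W'\times\{1\}$. Let $\tau$ rotate each $z\in S$ with $r(z)\le1$ by $-\chi(z)$, and let it be the identity elsewhere. This is a Dehn twist on each of two annuli. It commutes with the rotations, preserves $\alpha,r,\chi$, and satisfies
\[
\beta\circ\tau=\beta-\chi.
\]

Next we make $S$ incompressible. Consider the four curves
\[
x_2=\tfrac14,\quad x_2=\tfrac34,\quad x_2=x_1+\tfrac14,\quad x_2=x_1+\tfrac34
\]
in $W$, which avoid the collars. Placing them at different heights gives a link in the interior of $Z_0$. In a suitable basis $\gamma,\gamma',\mu$ of $H_1(Z_0)={\bb Z}^3$, their classes are $\gamma,\gamma+\mu,\gamma',\gamma'+\mu$. Any three of these are linearly independent. A nonseparating disk in $Z_0$ missing the link would give a nonzero functional that kills all four classes. An essential separating disk missing the link would split ${\bb Z}^3$ into summands of ranks $1$ and $2$, with each class in one summand. Both are impossible, so $S$ is incompressible in the link exterior. The exterior is also irreducible, because $Z_0$ is irreducible and no component of the link lies in a ball. As the exterior is not a solid torus, its boundary tori are incompressible too.

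Each component of the link has a tubular neighborhood $D^2\times{\bb R}/{\bb Z}$ on which $\alpha$ is the second coordinate. Replace $D^2$ by a torus with one open disk removed, and call the new manifold $Z$. Then $Z$ is orientable and aspherical, and $\pa Z=S$ is $\pi_1$-injective. Pinching the punctured tori back to disks gives a smooth map $Z\to Z_0$, by which we pull back $\alpha,\beta,r$. Note that $\alpha$ is still a submersion on $\{r>2\}$. Put
\[
M=M(Z,\tau),\qquad M_0=M(Z_0,\tau).
\]
By Step 1, these are closed orientable $9$-manifolds, and $M$ is aspherical. The pinch induces a map $M\to M_0$ of degree one, since it is a homeomorphism over the interior of the piece for $\sigma=\emptyset$.

Both manifolds carry the functions $r_i=r(z_i)$. Rotation of $z_i$ is a free circle action $R_i$ on $\{r_i<4\}$, with generator $\pa_i$. These actions commute and preserve all $r_j$. Since $\tau$ is the identity on $\{r\ge1\}$, we have
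\[
Q=\{r_1,r_2,r_3\ge1\}=N\times W'\times W'\times W'\quad\text{in }M_0.
\]

We now define two maps $M_0\to{\bb R}/{\bb Z}$. The first is $\bar\alpha=\sum\alpha(z_i)$. For the second, use bump functions of the collar coordinates to choose $u_i\colon Y\to{\bb R}$ that equals $\delta(v)$ near each facet $Y_v$ of color $i$ and vanishes at the center of $Y$. On the piece for $\sigma$, set
\[
\beta_0=\sum_{i=1}^3\beta(z_i)-\sum_{i\colon Z_i^\sigma=S}u_i(y)\chi(z_i).
\]
These formulas match because $\beta\circ\tau^{\delta}=\beta-\delta\chi$. On $Q$, we have $\beta_0=\Omega_0+\sum\beta(z_i)$ for a smooth map $\Omega_0\colon N\to{\bb R}/{\bb Z}$. Along a path from the center of one copy of $Y$ to the center of the next, crossing the facet $v$ from $-1$ to $1$, the map $\Omega_0$ increases by $\delta(v)$. So $\Omega_0$ represents $\omega$. By Step 2, there is a smooth $\psi\colon N\to{\bb R}$ such that $\Omega=\Omega_0+\psi$ is a submersion. Take a smooth function $\kappa$ that is supported in $(1,3)$ and equals $1$ near $2$, and put
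\[
\bar\beta=\beta_0+\kappa(r_1)\kappa(r_2)\kappa(r_3)\psi,\qquad
\varphi_n=n\bar\alpha+\bar\beta.
\]
We use the same names for the pullbacks to $M$. Observe that
\begin{equation}\label{rot}
d\bar\alpha(\pa_i)=0,\quad d\bar\beta(\pa_i)=1\qquad\text{on }\{r_i<2\}.
\end{equation}

Two compact subsets of $M$ will be important:
\[
U=\{\max r_i\le3\},\qquad E=\{\min r_i\le1\}.
\]

\begin{lemma*}
There is a smooth vector field $\xi$ on $M$, tangent to the hypersurfaces $\{r_j=1\}$, such that $d\bar\alpha(\xi)\ge0$. Moreover, every point where $d\bar\alpha(\xi)=0$ lies in the interior of $U$ and satisfies $d\bar\beta(\xi)>0$.
\end{lemma*}

\begin{proof}
The conditions are preserved by partitions of unity, so it suffices to find $\xi$ near each point. If some $r_i>2$, then $d\bar\alpha$ is nonzero in the $z_i$ direction. It is therefore independent of those $dr_j$ for which $r_j=1$, and there is a local field with the required tangency and with $d\bar\alpha(\xi)>0$. If all $r_j\le2$ and some $r_i<2$, we take $\xi=\pa_i$ and use \eqref{rot}. Finally, near a point with $r_1=r_2=r_3=2$, the manifold $M$ agrees with $Q$, and $\bar\beta=\Omega+\sum\beta(z_i)$. There we take a field in the $N$ direction with $d\Omega(\xi)>0$.
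\end{proof}

By compactness, $d\varphi_{n_0}(\xi)>0$ for some $n_0$, and we rescale $\xi$ so that $d\varphi_{n_0}(\xi)\ge1$. Then
\begin{equation}\label{speed}
d\varphi_n(\xi)\ge1+(n-n_0)\,d\bar\alpha(\xi)\qquad\text{for }n\ge n_0.
\end{equation}
So $\varphi_n\colon M\to{\bb R}/{\bb Z}$ is a fibration. Its fiber $P_n$ is connected by \eqref{rot}, and is therefore a closed aspherical $8$-manifold. Let $f_n\colon P_n\to P_n$ be the first return map of $\xi$.

\bigskip

\noindent{\bf Step 4}. The eigenvalue of the monodromy.

\bigskip

Let $t$ be a root of $t^2+3t+1$, and let ${\cal L}$ be the rank one local system on $M_0$ with holonomy $t^{[\varphi_n]}$. Let $E_0=\{\min r_i\le1\}\sub M_0$, so that $M_0=Q\cup E_0$.

For a nonempty set $I$ of colors, the set $\{r_i\le1\text{ for all }i\in I\}$ is a principal circle bundle under any $R_i$ with $i\in I$. The same holds for its intersection with $Q$. By \eqref{rot}, the holonomy around the circle is $t\ne1$, so all these sets are ${\cal L}$-acyclic. By Mayer--Vietoris, $E_0$ and $E_0\cap Q$ are ${\cal L}$-acyclic, and
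\[
H^*(M_0;{\cal L})\cong H^*(Q;{\cal L})\cong H^*(N;{\bb C}_t)\otimes H^*(W';{\cal L}')^{\otimes3}
\]
for a rank one local system ${\cal L}'$ on $W'$. The first factor is nonzero by Step 2. The others are nonzero because $W'$ has Euler characteristic $-2$.

A map of degree one is injective on cohomology with local coefficients, so $H^*(M;{\cal L})\ne0$. The Wang sequence then shows that $t$ or $t^{-1}$, according to the convention, is an eigenvalue of $f_n$ on $H^*(P_n;{\bb C})$. This holds for both roots.

\begin{conclusion*}
For all $n\ge n_0$, we have $\spr(f_n)\ge\lambda$, where $\lambda=(3+\sqrt5)/2$.
\end{conclusion*}

\bigskip

\noindent{\bf Step 5}. Growth in the universal cover.

\bigskip

We measure the spreading of a fundamental domain without regard to multiplicity. Counts of this kind underlie the entropy estimates of Manning \cite{manning} and Bowen \cite{bowen}.

\begin{definition*}
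Let $f$ be a homeomorphism of a closed manifold $P$, with a lift $\tilde f$ to the universal cover. Let $\Delta\sub\tilde P$ be a compact set whose translates cover $\tilde P$. Put
\[
\nu_m(f)=\#\{\gamma\in\pi_1P\colon \tilde f^m(\Delta)\cap\gamma\Delta\ne\emptyset\},\qquad
s(f)=\limsup_{m\to\infty}\frac{\log\nu_m(f)}{m}.
\]
\end{definition*}

Other choices of $\Delta$ and $\tilde f$ change $\nu_m$ by a bounded factor. Moreover, $\tilde f^{-m}(\Delta)$ meets $\gamma\Delta$ exactly when $\tilde f^m(\Delta)$ meets $f_*^m(\gamma)^{-1}\Delta$. Hence $s(f^{-1})=s(f)$.

\begin{proposition*}
We have $s(f_n)\to0$ as $n\to\infty$.
\end{proposition*}

\begin{proof}
The set $Z\cap\{r\le3\}$ consists of two solid tori, which deformation retract to the two annuli $S\cap\{r\le3\}$. Using the model $B_K$, we see that each component of $U$ is homotopy equivalent to a product of three annuli. Its fundamental group is ${\bb Z}^3$.

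Fix a compact $\Delta'\sub\tilde M$ whose translates cover $\tilde M$. There is a constant $C\ge1$ with the following properties. The lifted orbit segments of $\xi$ that start in a given translate of $\Delta'$ and have duration $\le1$ end in at most $C$ translates. Those that have duration $\le\ell$ and stay over $U$ end in at most $C(1+\ell)^3$ translates. The second property holds because $\Delta'$ meets finitely many components of the preimage of $U$, and a quotient of ${\bb Z}^3$ acts cocompactly on each of them.

Call an orbit segment of duration $1$ bad if it is not contained in $U$. By compactness and the lemma in Step 3, there is $c>0$ such that $\int d\bar\alpha\ge c$ on every bad segment. Neither $C$ nor $c$ depends on $n$.

Consider an orbit segment along which $\varphi_n$ increases by $m$. By \eqref{speed}, it has duration at most $m$ and satisfies $\int d\bar\alpha\le m/(n-n_0)$. Cut it into unit segments and a final shorter segment. The number $k$ of bad unit segments satisfies
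\[
k\le\eta m,\qquad \eta=\frac1{c(n-n_0)}.
\]
The other unit segments form $k+1$ runs in $U$, possibly empty, of total duration at most $m$. If the number of unit segments and the positions of the bad ones are fixed, then the lifts starting in $\Delta'$ end in at most $C^{2k+2}(1+\frac m{k+1})^{3k+3}$ translates of $\Delta'$. The lifts of $f_n^m$ are given, up to deck transformations, by flowing along such segments. Therefore $\nu_m(f_n)$ is bounded, up to a factor independent of $m$, by
\[
(m+1)\sum_{k\le\eta m}\binom mk C^{2k+2}\Big(1+\frac m{k+1}\Big)^{3k+3}.
\]
For $\eta<\frac12$, this gives
\[
s(f_n)\le-\eta\log\eta-(1-\eta)\log(1-\eta)+2\eta\log C+3\eta\log(1+\eta^{-1}).
\]
The right side tends to $0$ with $\eta$.
\end{proof}

In Step 6, multiplicities can be ignored only for cells of dimension $\ge3$. The lower dimensional cells will be absorbed by the $f_n$-invariant set $A_n=P_n\cap E$. The hypersurfaces $\{r_i=1\}$ and the fiber $P_n$ are mutually transverse, so $A_n$ is a subcomplex of a triangulation of $P_n$.

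\begin{lemma*}
The pair $(P_n,A_n)$ is $2$-connected, and $f_n|A_n$ is isotopic in $A_n$ to a homeomorphism of zero entropy.
\end{lemma*}

\begin{proof}
Triangulate $B_i$ so that $S$, the $Z_v$, and $\{r\le1\}$ are subcomplexes. Since $S$ and $Z$ are connected, there is a deformation of $B_i$ that preserves $S$ and each $Z_v$, fixes $\{r\le1\}$, and moves all vertices into $\{r\le1\}$. The product of the three deformations preserves $B_K$ and the image of $E$. A product cell of dimension $\le2$ has a vertex among its three factors, and so it is moved into the image of $E$. Thus $(M,E)$ is $2$-connected, and so is its infinite cyclic cover $(P_n,A_n)\times{\bb R}$.

Take a smooth function $\varrho\ge0$ that equals $1$ on $[0,1]$ and is supported in $[0,2)$, and put $\xi'=\sum\varrho(r_i)\pa_i$. By \eqref{rot}, we have $d\varphi_n(\xi')=\sum\varrho(r_i)\ge1$ on $E$. All convex combinations of $\xi$ and $\xi'$ preserve $E$ and are transverse to the fibers there. So $f_n|A_n$ is isotopic to the return map of $\xi'$. On the orbit of a point $x$, this return map acts by a fixed element of the torus generated by the $R_i$ with $r_i(x)<2$. Hence all its ergodic measures have zero entropy.
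\end{proof}

\bigskip

\noindent{\bf Step 6}. Continuous maps of small entropy.

\begin{proposition*}
Let $P$ be a closed triangulated manifold, and let $A$ be a subcomplex such that $(P,A)$ is $2$-connected. Let $f$ be a homeomorphism of the pair such that $f|A$ is homotopic in $A$ to a map of zero entropy. Then there is a constant $C$ such that, for every $m\ge1$, the map $f^m$ is homotopic to a continuous map $g$ with $h(g)\le\log(C\nu_m(f))$.
\end{proposition*}

\begin{proof}
Let $A_{(k)}$ be the union of $A$ and the $k$-skeleton of $P$. Fix a cellular map $P\to P$ that is homotopic to the identity relative to $A$ and sends $A_{(2)}$ into $A$. Let $u$ be a simplicial approximation of $f^m$, defined on a subdivision, followed by this fixed map. Then $u$ is cellular for the original triangulation, $u(A_{(2)})\sub A$, and $u\simeq f^m$ as maps of pairs. Simplicial approximation moves image points only within their carriers. So a lift of $u$ sends each simplex of $\tilde P$ into a union of at most $\ell=C\nu_m(f)$ open simplices, where $C\ge1$ is independent of $m$.

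We construct $g$ on $A_{(k)}$ by induction, so that it is homotopic to $u$ inside $A_{(k)}$ and has entropy at most $\log\ell$. For $k=2$, homotopy extension gives a map $g\colon A_{(2)}\to A$ with zero entropy on $A$, and hence on $A_{(2)}$.

Let $k\ge3$, and write $\tilde A_{(k)}$ for the preimage of $A_{(k)}$ in $\tilde P$. Extend the homotopy already constructed to a homotopy of $u$ inside $A_{(k)}$. This does not change the induced map on $H_k(\tilde A_{(k)},\tilde A_{(k-1)})$. The image of a lifted $k$-simplex is therefore a chain
\[
\sum_j d_j\tilde e_j,\qquad d_j\ne0,
\]
with at most $\ell$ terms. Since $\tilde A_{(k-1)}$ is simply connected, the relative Hurewicz theorem shows that this chain determines the homotopy class of the map $(D^k,\pa D^k)\to(\tilde A_{(k)},\tilde A_{(k-1)})$.

Identify each $k$-simplex not in $A$ with $D^2\times[-1,1]^{k-2}$, where $D^2\sub{\bb C}$ is the unit disk. In the simplex under consideration, choose one box $\frac12D^2\times I_j$ for each term of the chain, where the $I_j$ are disjoint small cubes in the interior of $[-1,1]^{k-2}$. Map the $j$-th box onto $\tilde e_j$ by
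\[
(z,w)\mapsto\big(2|z|\,(z/|z|)^{d_j},\,L_j(w)\big),
\]
where $L_j$ is the homothety from $I_j$ onto $[-1,1]^{k-2}$, and the first coordinate is $0$ for $z=0$. This map has degree $d_j$. The complement of the open boxes retracts to their boundaries joined by arcs, so we can extend the map by sending this complement into $\tilde A_{(k-1)}$. The result represents the required chain. After inserting a homotopy in a collar of $\pa D^k$ that misses the boxes, it has the prescribed boundary values and the prescribed homotopy class relative to the boundary. Projecting to $P$ defines $g$ on $A_{(k)}$.

An ergodic measure for $g$ is carried either by $A_{(k-1)}$ or by the compact set $\Lambda$ of points whose orbits always stay in the boxes. Since $|z|$ doubles at each step, we have $z=0$ on $\Lambda$. Since the $L_j$ expand, a point of $\Lambda$ is determined by the sequence of boxes it visits. So $g|\Lambda$ is a subshift in which each symbol has at most $\ell$ successors, and its entropy is at most $\log\ell$.
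\end{proof}

\bigskip

\noindent{\bf Step 7}. Passing to homeomorphisms.

\bigskip

A near-homeomorphism is a uniform limit of homeomorphisms. For a self map $\Phi$ of a compact metric space $X$, the inverse limit
\[
\varprojlim(X,\Phi)=\{(x_0,x_1,\dots)\colon\Phi(x_{i+1})=x_i\}
\]
has the shift homeomorphism $(x_0,x_1,\dots)\mapsto(x_1,x_2,\dots)$, whose entropy is $h(\Phi)$. Brown's theorem \cite{brown} says that the inverse limit is homeomorphic to $X$ if $\Phi$ is a near-homeomorphism. Barge and Martin \cite{bm} used this to turn noninvertible maps into attractors of homeomorphisms. We apply their method twice, once in each direction of time, so that we can also treat saddles and repellers.

\begin{proposition*}
Let $P$ be a closed smooth submanifold of ${\bb R}^q$, and let $f$ be a homeomorphism of $P$. Let $g_+$ and $g_-$ be continuous maps homotopic to $f$ and $f^{-1}$. If $l\ge2q-1$, then $P\times T^l$ has a homeomorphism $F$ with
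\[
\spr(F)=\spr(f),\qquad h(F)\le\max\{h(g_+),h(g_-)\}.
\]
\end{proposition*}

\begin{proof}
We start with a local model. Write points of ${\bb R}^l$ as $(y,w)\in{\bb R}^q\times{\bb R}^{l-q}$, and let $J_a=\{|y|\le a,\ |w|\le a\}$. We claim that there is a self map $G_+$ of $P\times{\bb R}^l$ with the following properties.
\begin{enumerate}
\item It equals $f\times id$ outside $P\times J_2$. Among such maps, it is a uniform limit of homeomorphisms and is homotopic to $f\times id$.
\item It takes each $(x,y,w)$ to a point of the form $(x',cy,w)$ with $0\le c\le1$.
\item It takes $(x,0,0)$ to $(g_+(x),0,0)$.
\end{enumerate}

Let $e$ embed $P$ smoothly in the open unit ball of ${\bb R}^q$. For nearby points $p,p'\in P$, one can choose a diffeomorphism taking $p$ to $p'$, depending continuously on $(p,p')$ and equal to the identity when $p=p'$. Composing such diffeomorphisms along a homotopy from $f$ to $g_+$, we get a continuous family $k_{x,s}$ of homeomorphisms of $P$, for $x\in P$ and $s\in[0,1]$, with
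\[
k_{x,0}=id,\qquad k_{x,1}(f(x))=g_+(x).
\]
Let $s$ decrease from $1$ to $0$ along the radii of a tubular neighborhood of $e(P)\times0$. This gives a continuous family $k^{y,w}$ of homeomorphisms of $P$ that is the identity for $(y,w)\notin J_1$ and satisfies $k^{e(x),0}=k_{x,1}$. Define
\[
H(x,y,w)=(k^{y',w}(f(x)),y',w),\qquad y'=y+(1-|y|)_+(1-|w|)_+\,e(x).
\]
Since $|e(x)|<1$, the map $y\mapsto y'$ is a homeomorphism for fixed $x,w$. So $H$ is a homeomorphism that preserves $P\times J_1$ and equals $f\times id$ elsewhere. Next choose a continuous function $c(|y|,|w|)\in[0,1]$ that is nondecreasing in $|y|$, is $0$ on $J_1$, and is $1$ outside $J_2$. Let $G_+$ be $H$ followed by $(x,y,w)\mapsto(x,cy,w)$. Properties 2 and 3 are immediate. Changing $c$ to $(1-s)c+s$ with $s>0$ gives homeomorphisms that approximate $G_+$ and join it to $H$. Shrinking the family $k$ and the displacement $y'-y$ joins $H$ to $f\times id$. This proves the claim. In the same way, we get $G_-$ from $f^{-1}$ and $g_-$.

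Let $\|x\|$ be the distance from $x\in{\bb R}/{\bb Z}$ to $0$. Take a circle homeomorphism, isotopic to the identity, that fixes $0$ and $\frac12$ and strictly decreases $\|x\|$ elsewhere. Let $\rho$ be its $l$-fold product on $T^l$, and let $V=\sum\|x_i\|$. Call a fixed point of $\rho$ low if at least $q$ of its coordinates are $0$, and high otherwise. Since $l\ge2q-1$, a high point has at least $q$ coordinates equal to $\frac12$. The level $V_0=(l-q)/2+\frac14$ separates the low points from the high points.

Around each fixed point, we identify a small box with $J_2$ by translating and scaling coordinates. For $y$ we use $q$ coordinates that are $0$ at a low point, and $q$ coordinates that are $\frac12$ at a high point. We take the boxes to be disjoint from each other and from $\{V=V_0\}$.

Put $X=P\times T^l$. Define $\Phi\colon X\to X$ to be $(id\times\rho)\circ G_+$ over the low boxes and $f\times\rho$ elsewhere. This is a near-homeomorphism homotopic to $f\times id$. By property 2, $V\circ\Phi\le V$, with equality only over the fixed points of $\rho$.

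Let $X_1=\varprojlim(X,\Phi)$, with shift $\Sigma$, and regard $V$ as a function on $X_1$ via $x_0$. A point of $O=P\times\{V>V_0\}$ has exactly one preimage under $\Phi$, and this preimage lies in $O$. So $X_1\to X$ is a homeomorphism over $O$, and $\Sigma=f^{-1}\times\rho^{-1}$ there. We may therefore define $\Psi\colon X_1\to X_1$ to be $(id\times\rho^{-1})\circ G_-$ over the high boxes and $\Sigma$ elsewhere. This is a near-homeomorphism homotopic to $\Sigma$.

We have $V(\Psi(x))\ge V(x)$, with equality only if $x$ and $\Psi(x)$ lie over the same fixed point of $\rho$. So each ergodic measure for $\Psi$ is carried by the orbits that stay over one fixed point. Over a high point, this system is $(P,g_-)$. Over a low point, it is the shift on $\varprojlim(P,g_+)$. It follows that
\[
h(\Psi)\le\max\{h(g_+),h(g_-)\}.
\]
Let $F$ be the shift on $X_2=\varprojlim(X_1,\Psi)$. Then $h(F)=h(\Psi)$, and $X_2\cong X_1\cong X$ by Brown's theorem. By the continuity of \v{C}ech cohomology, the projections $X_2\to X_1\to X$ induce isomorphisms on cohomology. Under these, $F^*$ corresponds to $(\Psi^*)^{-1}=(\Sigma^*)^{-1}$, and hence to $\Phi^*=(f\times id)^*$. So $\spr(F)=\spr(f)$.
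\end{proof}

We can now prove the theorem. Given $\epsilon>0$, use Step 5 to choose $n$ with $s(f_n)=s(f_n^{-1})<\epsilon\log\lambda$. By the lemma in Step 5, the proposition in Step 6 applies to both $f_n$ and $f_n^{-1}$. For large $m$, it gives continuous maps $g_\pm\simeq f_n^{\pm m}$ with
\[
h(g_\pm)<\epsilon\,m\log\lambda.
\]
By Whitney's embedding theorem, $P_n$ embeds in ${\bb R}^{16}$. For $d\ge39$, we may thus apply the last proposition to $f_n^m$, with $q=16$ and $l=d-8$. Together with Step 4, this gives a homeomorphism $F$ of $P_n\times T^{d-8}$ such that
\[
\spr(F)\ge\lambda^m>1,\qquad h(F)<\epsilon\log\spr(F).
\]
The universal cover $\tilde P_n\times{\bb R}^{d-8}$ is a contractible smooth manifold that is simply connected at infinity. By \cite{st2}, it is homeomorphic to ${\bb R}^d$.

\end{document}
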